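\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sym}{\operatorname{sym}^2}
\newcommand{\sumstar}{\sideset{}{^{*}}\sum}
\newcommand{\Av}{\mathbb{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Non-vanishing of modular $L$-functions]{Non-vanishing of modular
$L$-functions on average over the level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the second moment of modular $L$-functions, averaged over levels
of size $Q$, with a mollifier of length $Q^{1-\eps}$. It follows
unconditionally that, among the newforms of fixed weight $k\ge4$ and
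squarefree level, at least $2/3$ of the even ones have $L(1/2,f)\neq0$ and at
least $26/27$ of the odd ones have $L'(1/2,f)\neq0$.
\end{abstract}

\maketitle

\section{Introduction}

We show, without any unproved hypothesis, that at least two thirds of the
$L$-functions
\begin{equation}
L(s,f)=\sum_{n\ge1}\lambda_f(n)n^{-s}
\end{equation}
of holomorphic newforms with root number $+1$ are non-zero at $s=1/2$, when
the forms are ordered by their level.

Here is the precise setting. Fix an even integer $k\ge4$. Let $\FF^{\pm}(Q)$
be the set of normalized newforms of weight $k$, trivial character, squarefree
level $N\le Q$ and root number $\pm1$. At each squarefree level either sign
occurs for
\begin{equation}\label{count}
\frac{k-1}{24}\varphi(N)+O(N^{5/6})
\end{equation}
forms \cite[Corollary 2.14]{ILS}. One expects that $L(1/2,f)\ne0$ for almost
all even forms and that $L'(1/2,f)\neq0$ for almost all odd forms.

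After the work of Duke \cite{Du}, positive proportions were obtained by
VanderKam \cite{Va} and by Kowalski and Michel \cite{KM1}. Iwaniec and Sarnak
\cite{IS} reached $1/2$ of the even forms, and Kowalski, Michel and VanderKam
\cite{KMV} reached $7/8$ of the odd forms (in weight two and prime level).
These results concern a single level $N$ and rest on a mollifier of length
$N^{1/2-\eps}$. Under the Generalized Riemann Hypothesis, which here must
include the functions $L(s,f)$ themselves, Iwaniec, Luo and Sarnak \cite{ILS}
obtained $9/16$ and $15/16$. Baluyot, Chandee and Li \cite{BCL} studied the low
zeros with an additional average over the level, and in that setting Chandee,
Li and Milinovich \cite{CLM} obtained $69.8\%$ and $97.8\%$, again under the
Generalized Riemann Hypothesis. We know of no published unconditional
improvement of $1/2$ and $7/8$ in fixed weight, with or without an average
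over the level.

\begin{theorem}\label{thm1}
Let $k\ge4$ be even. As $Q\to\infty$ we have
\begin{align}
\#\{f\in\FF^+(Q):L(\tfrac12,f)\ne0\}
 &\ge\Big(\frac23-o(1)\Big)|\FF^+(Q)|,\\
\#\{f\in\FF^-(Q):L'(\tfrac12,f)\ne0\}
 &\ge\Big(\frac{26}{27}-o(1)\Big)|\FF^-(Q)|.
\end{align}
\end{theorem}

Thus for at least $22/27$ of all these forms the order of vanishing is the
least that the root number permits. The improvement comes from a mollifier of
length $Q^{1-\eps}$, which we now describe.

Every orthogonal basis in $S_k(\Gamma_0(N))$ will be scaled so that its
members have Petersson norm $\langle F,F\rangle=\Gamma(k-1)(4\pi)^{1-k}$. Let
$A(F)$ be the first Fourier coefficient of $F$, and put
\begin{equation}
\Lambda_\alpha(F)=N^{\alpha/2}\frac{(2\pi)^{k/2}}{\Gamma(k/2)}
\int_0^\infty F(i\eta)\eta^{k/2+\alpha}\frac{d\eta}{\eta},\qquad
\gamma(\alpha)=\frac{\Gamma(k/2+\alpha)}{(2\pi)^{\alpha}\Gamma(k/2)}.
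\end{equation}
If $F$ is a multiple of a newform $f$ of level $N$, then
$\Lambda_\alpha(F)=A(F)N^{\alpha/2}\gamma(\alpha)L(\frac12+\alpha,f)$. This is
an even or an odd function of $\alpha$ according to the root number.

Small primes are treated separately. Fix a large number $y$, let $R$ be the
product of the primes $p\le y$, and put $\vartheta=\varphi(R)/R$. Fix
$N_0\mid R$ and consider the levels $N=N_0N_1$ with $(N_1,R)=1$. Let
$\Phi\ge0$ be smooth, compactly supported in $(0,\infty)$ and not identically
zero. The symbol $\Av$ denotes the average over these $N_1$, squarefree or
not, with weights proportional to $\Phi(N_1/Q)$.

Let $\BB(N)$ be an orthogonal basis of the forms of level $N$ which are new at
every $p\mid N_0$. We take its members to be eigenforms of the Hecke operators
$T_m$ with $(m,N)=1$ and of the Atkin--Lehner involutions $W_p$ with
$p\mid N_0$. The eigenvalues are $\lambda_F(m)$, normalized so that
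$|\lambda_F(p)|\le2$, and $w_F(p)=\pm1$. For $p\le y$ put
\begin{equation}\label{Lp}
L_p(F)=\begin{cases}
(1-\lambda_F(p)p^{-1/2}+p^{-1})^{-1}&\text{if }p\nmid N_0,\\
(1+w_F(p)p^{-1})^{-1}&\text{if }p\mid N_0.\end{cases}
\end{equation}
Let $\LL=\frac12\log Q$ and $M=Q^{\Delta/2}$. Given a real polynomial $P$ with
$P(0)=P'(0)=0$, let
\begin{equation}
x(m)=\mu(m)\,\LL\,P\Big(\frac{\log(M/m)}{\LL}\Big)
\qquad\text{if } m\le M,\ (m,R)=1,
\end{equation}
and $x(m)=0$ otherwise. The mollifier is
\begin{equation}\label{moll}
M(F)=\vartheta\prod_{p\le y}L_p(F)^{-1}
\sum_{(m,N)=1}\frac{x(m)\lambda_F(m)}{\sqrt m}.
\end{equation}

\begin{theorem}\label{thm2}
Let $0<\Delta<2$, $\alpha=a/\LL$ and $\beta=b/\LL$. Let $\psi(F)$ be a fixed
continuous function of the eigenvalues of $F$ at the primes $p\le y$. As
$Q\to\infty$ we have, uniformly for complex $a,b$ with $|a|,|b|\le1$,
\begin{align}
\Av\sum_{F\in\BB(N)}\psi(F)|A(F)|^2&\to\nu(\psi),\\
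\Av\sum_{F\in\BB(N)}\psi(F)\Lambda_\alpha(F)\overline{A(F)}M(F)
 &\to A_1C_1(a)\nu(\psi),\\
\Av\sum_{F\in\BB(N)}\psi(F)\Lambda_\alpha(F)
\overline{\Lambda_{\bar\beta}(F)}M(F)^2&\to A_2C_2(a,b)\nu(\psi).
\end{align}
The measure $\nu$ is the product of the Sato--Tate measures at the primes
$p\mid R/N_0$ and of the measures giving mass $\frac12(1-\frac1p)$ to each
sign at the primes $p\mid N_0$. The constants $A_1,A_2$ depend only on $y$
and are $1+O(1/y)$. Finally $C_1(a)=e^a(P'(\Delta)+aP(\Delta))$ and
\begin{equation}\label{C2}\begin{split}
C_2(a,b)={}&2\,\frac{\sinh(a+b)}{a+b}
\int_0^\Delta\big((P''+abP)^2+(a+b)^2P'^2\big)\\
&+2\cosh(a+b)\big(P'(\Delta)^2+abP(\Delta)^2\big).
\end{split}\end{equation}
\end{theorem}

The proportions in Theorem \ref{thm1} can be read off from this. Let $\psi>0$,
and let $\Lambda(F)$ be either $\Lambda_0(F)$ or the derivative of
$\Lambda_\alpha(F)$ at $\alpha=0$. The limits above may be differentiated in
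$a$ and $b$, so Cauchy's inequality gives
\begin{equation}\label{CS}
\liminf_{Q\to\infty}\ \Av\sum_{\substack{F\in\BB(N)\\ \Lambda(F)\ne0}}
\psi(F)|A(F)|^2\ge\big(\kappa+O(1/y)\big)\nu(\psi),
\end{equation}
where in the two cases
\[
2\kappa=\frac{P'(\Delta)^2}{P'(\Delta)^2+\int_0^\Delta P''^2},\qquad
2\kappa=\frac{(P(\Delta)+P'(\Delta))^2}
{(P(\Delta)+P'(\Delta))^2+\frac13\int_0^\Delta P''^2}.
\]
Choose $P''(x)=1$ in the first case and $P''(x)=1+\Delta-x$ in the second.
Then
\begin{equation}\label{kappa}
2\kappa=1-(1+\Delta)^{-1},\qquad 2\kappa=1-(1+\Delta)^{-3},
\end{equation}
and these tend to $2/3$ and $26/27$ as $\Delta\to2$. The factor $2$ accounts
for the fact that half of the forms have each sign. In the Appendix we remove
the weights from \eqref{CS} and complete the proof of Theorem \ref{thm1}.

\begin{remark}
Iwaniec and Sarnak \cite{IS} showed that passing $1/2$ is tied to the problem
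of the exceptional zero of a real character $\chi$. That connection requires
the levels to be restricted by the value of $\chi(-N)$, which we do not do.
Our proof uses none of the recently announced zero-free half-planes. The
classical zero-free region of $\zeta(s)$ is enough for Theorem \ref{thm2}.
\end{remark}

\begin{remark}
Theorem \ref{thm1} stays a little below the conditional proportions of
\cite{CLM}, and the conjectured density one remains open. We do not treat
weight two, where the function $K$ of Section \ref{sec3} decays too slowly for
our estimates.
\end{remark}

The proof of Theorem \ref{thm2} starts from an exact formula for the second
moment twisted by $\lambda_F(\ell)$. Its off-diagonal part is a sum of
$\tau(h)\tau(\ell+Nh)$ over $|h|$ up to about $\ell/N$. Summing over $N$
first, we meet the divisor function in a progression to the complementary
modulus $h$. For $\ell<Q^{2-\eps}$ the large sieve disposes of the remainder
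terms, whatever the coefficients of the mollifier. The polar terms look too
large by a factor $\ell/Q$. However their leading part is the integral of a
matrix coefficient of the discrete series against a function invariant under
a unipotent subgroup, and so it vanishes. What is left of them is small
because of the M\"obius function.

Several of these ingredients are borrowed. Exact formulas of this kind go back
to Kuznetsov and Bykovskii (see \cite{IS} and the references in \cite{BF}),
and our derivation is a classical form of the relative trace formula of
\cite{RR}, \cite{WYZ}. The passage to the complementary divisor is due to
Hooley \cite{Ho}. Conrey, Iwaniec and Soundararajan combined it with the
oscillation of the M\"obius function in their asymptotic large sieve
\cite{CIS1}, and in this way handled mollifiers of length $q^{1-\eps}$ for
Dirichlet $L$-functions \cite{CIS2}. A complementary level appears in
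\cite{BCL}, by way of the Kuznetsov formula. The optimization leading to
\eqref{kappa} is the usual one, as in \cite{KMV}. To the best of our
recollection, averaging over the level in order to lengthen the mollifier was
already considered by Iwaniec and Sarnak in the work announced in \cite{IS}.

\section{Unfolding the moments}\label{sec2}

For an operator $U$ on $S_k(\Gamma_0(N))$ put
\begin{gather*}
I_0(N;U)=\sum_FA(UF)\overline{A(F)},\qquad
I_1(N;U)=\sum_F\Lambda_\alpha(UF)\overline{A(F)},\\
I_2(N;U)=\sum_F\Lambda_\alpha(UF)\overline{\Lambda_{\bar\beta}(F)},
\end{gather*}
where $F$ runs over an orthogonal basis of the whole space. In this section
$U=T_\ell W_D$, where $(\ell,N)=1$ and $D$ is a fixed divisor of $N$ with
$D<N$ and $(D,N/D)=1$. This operator is self-adjoint. We assume that $N$ is
large and that $\alpha,\beta\ll1/\log N$.

\begin{lemma}\label{lem21}
We have $I_0(N;T_\ell W_D)=\delta_{\ell=D=1}+O_\ell(1/N)$ and
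\[
I_1(N;T_\ell W_D)=\delta_{D=1}N^{\alpha/2}\gamma(\alpha)\ell^{-1/2-\alpha}
+O\big(\ell^{(k-1)/2}N^{-k/2}\big).
\]
\end{lemma}

\begin{proof}
The form $\sum_F\overline{A(UF)}F$ is $\ell^{(k-1)/2}$ times the image under
$W_D$ of the $\ell$-th Poincar\'e series. The terms of that image are indexed
by certain pairs of integers $\pm(c,d)$, and they are bounded by
$D^{k/2}|Ncz+Dd|^{-k}$. A term with $c=0$ occurs only for $D=1$, when it
equals $e(\ell z)$. No term has $d=0$, because $D<N$. The first formula follows
by integrating along $\Im z=1$. For the second, apply $\Lambda_\alpha$ term by
term. A term with $cd\ne0$ gives $O(|Ncd|^{-k/2}|cd|^{|\alpha|})$, and this is
summable.
\end{proof}

Write $u=\frac12(\alpha+\beta)$ and $v=\frac12(\alpha-\beta)$. Put
$\tau_v(n)=\sum_{ad=|n|}(a/d)^v$ if $n$ is a non-zero integer, and
$\tau_v(n)=0$ for all other real $n$. On $SL_2(\R)$ define
\begin{equation}\label{omega}
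\omega\begin{pmatrix}a&b\\c&d\end{pmatrix}
=\frac{(k-1)!}{2(2\pi)^k}\big(a+d+i(c-b)\big)^{-k}.
\end{equation}
For real $x\ne0,-1$ let
\begin{equation}\label{K}
K(x)=2\sum\int_0^\infty\!\!\int_0^\infty
\omega\begin{pmatrix}at&b/s\\cs&d/t\end{pmatrix}
s^{2u}t^{2v}\,\frac{ds}{s}\frac{dt}{t},
\end{equation}
where the sum is over the four matrices of $SL_2(\R)$ with $|a|=|d|$,
$|b|=|c|$ and $bc=x$.

\begin{lemma}\label{lem22}
We have
\begin{equation}\label{exact}\begin{split}
\sqrt\ell\,I_2(N;T_\ell W_D)={}&\delta_{D=1}\tau_v(\ell)
\sum_\pm\gamma(\pm\alpha)\gamma(\pm\beta)\zeta(1\pm2u)
\Big(\frac N\ell\Big)^{\pm u}\\
&+\sum_{h\ne0}\tau_u(h)\,\tau_v\Big(\frac{\ell+Nh/D}{D}\Big)
K\Big(\frac{Nh}{D\ell}\Big).
\end{split}\end{equation}
\end{lemma}

\begin{proof}
By analytic continuation we may suppose that $\Re u>0$. Apply $T_\ell W_D$ to
the reproducing kernel
\[
\sum_FF(z)\overline{F(z')}=\frac{(k-1)!}{2(2\pi)^k}
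\sum_{\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_0(N)}
\Big(\frac{az+b-\overline{z'}(cz+d)}{i}\Big)^{-k}.
\]
With $s=\sqrt{\eta_1\eta_2}$ and $t=\sqrt{\eta_1/\eta_2}$ this gives
\[
s^k\sqrt\ell\sum_F(UF)(i\eta_1)\overline{F(i\eta_2)}
=\sum_{Dad-Nbc/D=\ell}\omega\bigg(\frac1{\sqrt{D\ell}}
\begin{pmatrix}Dat&b/s\\Ncs&Dd/t\end{pmatrix}\bigg).
\]
To obtain $\sqrt\ell\,I_2$ we integrate this against
$c_kN^us^{2u}t^{2v}\cdot2\,ds\,dt/st$, where $c_k=(2\pi)^k\Gamma(k/2)^{-2}$.
The constant $c_k$ plays no role in the off-diagonal terms, and from now on we
regard it as included in the definition \eqref{K} of $K$.

No term has $ad=0$, since $N/D$ does not divide $\ell$. Group the terms with
$bc=h\ne0$ and $ad=n$. Rescale $s$ and $t$ so that opposite entries have equal
absolute value. This produces the factor $|b/Nc|^u|d/a|^v$, so these terms
contribute $\tau_u(h)\tau_v(n)K(Nh/D\ell)$. The integration term by term is
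justified by Lemma \ref{lem31} below.

Terms with $bc=0$ exist only for $D=1$. By the Lipschitz formula, those with
$c=0$ add up to
\[
s^k\ell^{k/2}\sum_{\substack{ad=\ell\\a,d>0}}\Theta(a\eta_1+d\eta_2),\qquad
\Theta(\xi)=\sum_{m\ge1}m^{k-1}e^{-2\pi m\xi}.
\]
Each double integral is a beta integral times
$\int_0^\infty\Theta(\xi)\xi^{k+2u-1}d\xi$, and we get the term of
\eqref{exact} with the plus sign. Omitting $b=0$ from this sum replaces
$\Theta(\xi)$ by $\Theta(\xi)-(k-1)!(2\pi\xi)^{-k}$. The Mellin transform then
converges for $-k<2\Re u<0$, and it is the analytic continuation of the
previous one. The substitution $\eta_i\mapsto1/N\eta_i$ carries the terms with
$b=0$, $c\ne0$ to those with $c=0$, $b\ne0$, and it changes $(\alpha,\beta)$ to
$(-\alpha,-\beta)$. Hence they give the term with the minus sign.
\end{proof}

\section{Properties of $K(x)$}\label{sec3}

Put $\rho=\min(|x|,|1+x|)$, and suppose that $|u|+|v|\le1/10$.

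\begin{lemma}\label{lem31}
For every $j\ge0$ we have
\[
\rho^jK^{(j)}(x)\ll_j\begin{cases}
\rho^{-|u|-|v|}\log(2/\rho)&\text{if }\rho\le1,\\
\rho^{-2}&\text{if }\rho>1.\end{cases}
\]
For $j=0$ the same holds with absolute values inside the integral \eqref{K}.
\end{lemma}

\begin{proof}
On $SL_2(\R)$ we have $|a+d+i(c-b)|^2=2+a^2+b^2+c^2+d^2$. Hence $\omega$ in
\eqref{K} is
\[
\ll\big(1+|1+x|(t^2+t^{-2})+|x|(s^2+s^{-2})\big)^{-2}.
\]
The entries depend on $x$ only through the factors $|1+x|^{1/2}$ and
$|x|^{1/2}$, so $\rho^j\partial_x^j\omega$ satisfies the same bound.
Integration over $s$ and $t$ gives the result.
\end{proof}

It follows that the transforms
\begin{equation}\label{Ktilde}
\widetilde K_\pm(s)=\int_{-\infty}^\infty K(x)|x|^{s-1}|1+x|^{\pm v}\,dx
\end{equation}
are holomorphic for $|u|+|v|<\Re s<2-|v|$.

\begin{lemma}\label{lem32}
Both $\widetilde K_+(s)$ and $\widetilde K_-(s)$ vanish at $s=1+u$ and at
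$s=1-u$.
\end{lemma}

\begin{proof}
The variables $x,s,t$ and the signs in \eqref{K} are coordinates on the part
of $SL_2(\R)$ where no entry is zero. In these coordinates the Haar measure
$da\,db\,dc/|a|$ is $dx\,ds\,dt/st$. In terms of the entries of the matrix $g$
so parametrized,
\[
|x|^us^{2u}=|c|^{2u},\quad |x|^{-u}s^{2u}=|b|^{-2u},\quad
|1+x|^vt^{2v}=|a|^{2v},\quad |1+x|^{-v}t^{2v}=|d|^{-2v}.
\]
Thus each of the four values is an absolutely convergent integral over
$SL_2(\R)$ of $\omega(g)$ times a function of one row or one column of $g$.
Such a function is constant on the left or right cosets of a one-parameter
unipotent subgroup. On each coset $\omega$ has the form
$(\xi_0+\xi_1\xi)^{-k}$ with $\xi\in\R$. Here $\xi_1\neq0$ because $\omega$
tends to zero at infinity, and the linear function has no real zero. Therefore
the integral over $\xi$ is zero.
\end{proof}

\section{Passing to the complementary divisor}\label{sec4}

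We return to the levels $N=N_0N_1$. Fix $D\mid N_0$ and a number $\ell_0$
composed of primes dividing $R/N_0$. Until the Appendix, implied constants may
depend on $y,\ell_0,P,\Delta,\Phi$ and $\eps$. Let
\[
\MM=\sum_{(m,N)=1}x(m)m^{-1/2}T_m.
\]
Our main task is to evaluate $\Av\,I_2(N;T_{\ell_0}W_D\MM^2)$. This is entire
in $a$ and $b$, so by the maximum principle we may assume that $|a|=2$ and
$|b|=3$. Then $|u|\asymp|v|\asymp1/\log Q$.

By the Hecke relations,
\begin{equation}\label{z}
T_{\ell_0}\MM^2=\sum_{(d\ell,N_1)=1}z(d,\ell)\sqrt\ell\,T_\ell,\qquad
z(d,\ell)=\frac{\sqrt{\ell_0}}{d\ell}
\sum_{\ell_0n_1n_2=\ell}x(dn_1)x(dn_2).
\end{equation}
Note that $z(d,\ell)\ll Q^\eps/d\ell$, and that it vanishes unless
$\ell\le\ell_0M^2/d^2$.

Insert \eqref{exact}, and let $\mathcal O$ be the sum of the terms with
$h\neq0$ over $N_1$, with the weight $\Phi(N_1/Q)$. We shall prove that
\begin{equation}\label{goal}
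\mathcal O=o(Q).
\end{equation}
Put $g_0=N_0/D$, $N'=N/D=g_0N_1$ and $\Phi_0(\xi)=\Phi(\xi/g_0)$. We remove the
condition $(N_1,Rd\ell)=1$ by M\"obius inversion. Since $(\ell,D)=1$, the
condition $D\mid\ell+N'h$ forces $(N'h,D)=1$. Hence
\begin{equation}\label{O}
\mathcal O=\sum_{d,\ell}z(d,\ell)
\sum_{\substack{r\mid Rd\ell\\(r,D)=1}}\mu(r)S(\ell,g_0r),
\end{equation}
where for $(g\ell,D)=1$ we put
\[
S(\ell,g)=\sum_{g\mid N'}\Phi_0\Big(\frac{N'}Q\Big)
\sum_{\substack{h\ne0\\(h,D)=1}}\tau_u(h)\,
\tau_v\Big(\frac{\ell+N'h}{D}\Big)K\Big(\frac{N'h}{\ell}\Big).
\]
Now take $n=(\ell+N'h)/D$ as the variable in place of $N'$. Then
\begin{gather}
S(\ell,g)=\sum_{\substack{h\ne0\\(h,D)=1}}\tau_u(h)
\sum_{Dn\equiv\ell\ (\mathrm{mod}\ g|h|)}\tau_v(n)G_{\ell,h}(n),\label{S}\\
G_{\ell,h}(\xi)=\Phi_0\Big(\frac{D\xi-\ell}{hQ}\Big)
K\Big(\frac{D\xi}{\ell}-1\Big).\notag
\end{gather}

Suppose that the Dirichlet series $\sum_{n\ge1}t(n)n^{-s}$ has at most simple
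poles at $s=1\pm v$, with residues $t_\pm$. By the \emph{polar term} of
$\sum_{n\ge1}t(n)G(n)$ we mean
$\sum_\pm t_\pm\int_0^\infty G(\xi)\xi^{\pm v}d\xi$. For a sum over all
$n\neq0$ we add the corresponding expression for $n<0$. This notion is linear
in $t$, and it is compatible with a substitution $n=rn'$.

For $(j,c)=1$ consider the Estermann function
$Z(s,j/c)=\sum_{n\ge1}\tau_v(n)e(jn/c)n^{-s}$. It is holomorphic except for
simple poles at $s=1\pm v$, with residues $\zeta(1\pm2v)c^{-1\mp2v}$. It has
polynomial growth in vertical strips, and by its functional equation
\begin{equation}\label{est}
Z(-\eps+it,j/c)\ll\big(c(1+|t|)\big)^{1+2\eps};
\end{equation}
see \cite[Lemma 3.7]{Mo}. Detect the congruence in \eqref{S} by additive
characters, and replace the inner sum by its polar term. The result is
\begin{equation}\label{Ssharp}
S^\sharp(\ell,g)=\sum_\pm\zeta(1\pm2v)\sum_{\substack{h\ne0\\(h,D)=1}}
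\tau_u(h)\frac{\sigma_\pm(g|h|,\ell)}{g|h|}
\int_{-\infty}^\infty|\xi|^{\pm v}G_{\ell,h}(\xi)\,d\xi,
\end{equation}
where
\begin{equation}\label{sigma}
\sigma_\pm(q,\ell)=\sum_{c\mid q}c^{-1\mp2v}
\sumstar_{j\,(\mathrm{mod}\ c)}e(j\ell/c).
\end{equation}
Let $\mathcal O^\sharp$ be the sum \eqref{O} with $S^\sharp$ in place of $S$.
We treat $\mathcal O-\mathcal O^\sharp$ and $\mathcal O^\sharp$ in the next
two sections.

\section{Estimating the remainder terms}\label{sec5}

Let $E_r(j/c;G)$ be the sum $\sum_n\tau_v(rn)e(jn/c)G(n)$ minus its polar
term.

\begin{lemma}\label{lem51}
Let $C,T\ge1$ and $V>0$. Suppose that $G$ is supported in an interval of
length $O(V)$ on which $|\xi|\asymp VT\gg1$, and that $G^{(i)}\ll_iV^{-i}$ for
all $i\ge0$. Then for every $V'\ge0$ we have
\[
(V'+C^2)\sum_{C\le c<2C}\ \sumstar_{j\,(\mathrm{mod}\ c)}|E_r(j/c;G)|^2
\ll(1+V+V')\,C^4T^2\,\big(QrCT(1+V)\big)^\eps.
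\]
\end{lemma}

\begin{proof}
We suppress the last factor. By the Hecke relation for $\tau_v$,
\[
\sum_{n\ge1}\tau_v(rn)e(jn/c)n^{-s}
=\sum_{\delta\mid r}\mu(\delta)\tau_v(r/\delta)\delta^{-s}Z(s,j\delta/c).
\]
On the line $\Re s=-\eps$ the Mellin transform of $G$ is
$\ll T^{-1}(1+|s|/T)^{-3}$. Mellin inversion and \eqref{est} give
$E_r(j/c;G)\ll cT$. So the double sum is $\ll C^4T^2$, and this is enough if
$C^2\le1+V+V'$.

The same identity shows that the polar term is $\ll V/c$. Together with the
additive large sieve \cite[Theorem 7.11]{IK}, this bounds the double sum by
$(C^2+V)(1+V)$. That is enough if $C^2>1+V+V'$.
\end{proof}

\begin{proposition}\label{prop52}
Let $g,r,L\le Q^3$ with $(gr,D)=1$. Let $z_\ell$ be any complex numbers
supported on $L\le\ell<2L$ with $r\mid\ell$ and $(\ell,D)=1$. Then
\begin{equation}\label{rem}
\sum_\ell z_\ell\big(S(\ell,gr)-S^\sharp(\ell,gr)\big)\ll
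Q^\eps\,\frac{gL}{Q}\Big(\frac Lr\sum_\ell|z_\ell|^2\Big)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
The congruence $Dn\equiv\ell\pmod{gr|h|}$ means that $n=rn'$ with
$Dn'\equiv\ell/r\pmod{g|h|}$. We detect the latter by additive characters.
Then the left side of \eqref{rem} becomes
\begin{equation}\label{rem2}
\sum_{\substack{h\ne0\\(h,D)=1}}\frac{\tau_u(h)}{g|h|}\sum_{c\mid gh}\
\sumstar_{j\,(\mathrm{mod}\ c)}\ \sum_\ell z_\ell\,
e\Big(-\frac{j\ell}{cr}\Big)E_r\Big(\frac{Dj}{c};G_{\ell,h}(r\,\cdot)\Big).
\end{equation}

Fix the sign of $h$, and split into dyadic ranges $H\le|h|<2H$ and
$C\le c<2C$. Put $Y=HQ$, so that $C\ll gY/Q$ and $|D\xi-\ell|\asymp Y$ on the
support of $G_{\ell,h}(\xi)$. By a smooth dyadic partition of unity we also
fix the sign of $\xi$ and suppose that $|\xi|\asymp X$. Let $c_0>0$ be small
in terms of $\Phi_0$. There are two cases.

(i) If $Y\le c_0L$, then $X\asymp L$. Divide the range of $\ell$ into
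intervals $J$ of length $Y$. For $\ell\in J$ the variable $\xi$ stays in an
interval of length $O(Y)$. Put $V=Y/r$ and $T=L/Y$.

(ii) If $Y>c_0L$, then $X\ll Y$. Take the single interval $J=[L,2L)$, and put
$V=X/r$ and $T=1$.

Suppose first that $X\ge r/10$. We suppress factors $(QY)^\eps$, which in
particular cover the number of choices of $C$ and $X$. By Lemma \ref{lem31},
in either case the localized weight is bounded by $\Xi=\min(1,(L/Y)^2)$. Each
differentiation in $\xi$, $\ell$ or $h$ divides this bound by $rV$, $|J|$ or
$H$ respectively. We apply partial summation in $\ell$ and $h$. This replaces
the weight in \eqref{rem2} by $\Xi\,G$, where $G$ is independent of $\ell$ and
$h$ and satisfies the conditions of Lemma \ref{lem51}, at the cost of
shortening the ranges of $\ell$ and $h$.

For a given $c$, the sum of $1/g|h|$ over $H\le|h|<2H$ with $c\mid gh$ is
$O(1/c)$. Also $(c,D)=1$. Thus the contribution of $J$ is bounded by sums of
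the form
\[
\frac{\Xi}{C}\sum_{\substack{C\le c<2C\\(c,D)=1}}\
\sumstar_{j\,(\mathrm{mod}\ c)}
\Big|\sum_{\ell\in J'}z_\ell\,e\Big(-\frac{j\ell}{cr}\Big)\Big|\,
\Big|E_r\Big(\frac{Dj}{c};G\Big)\Big|,\qquad J'\subset J.
\]
Use Cauchy's inequality, the large sieve in the variable $\ell/r$, and Lemma
\ref{lem51} with $V'=|J|/r$. Since $V+V'\ll Y/r$, we get the bound
\begin{equation}\label{block}
\Xi\,CT\Big(1+\frac Yr\Big)^{1/2}\Big(\sum_{\ell\in J}|z_\ell|^2\Big)^{1/2}.
\end{equation}

In case (i) we have $CT\ll gL/Q$, and only $O(L/(Y+r))$ of the intervals $J$
contain a multiple of $r$. By Cauchy's inequality the sum of \eqref{block}
over $J$ is bounded by the right side of \eqref{rem}. In case (ii) we have
$r\ll L\ll Y$, and \eqref{block} is bounded by the right side of \eqref{rem}
times $(L/Y)^{1/2}$. In both cases the sum over dyadic $Y$ is acceptable.

Finally, the pieces with $X<r/10$ belong to case (ii) and contain no multiple
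of $r$. There $E_r$ is minus the polar term, which is $\ll V/c$. So
\eqref{block} holds with an extra factor $(X/r)^{1-\eps}$, and these pieces
can be summed as well.
\end{proof}

Now return to \eqref{O}. Write the squarefree number $r$ as $r_1r_2$ with
$r_1=(r,Rd)$, so that $r_2\mid\ell$. For fixed $d,r_1,r_2$ and dyadic
$L\ll M^2/d^2$ apply Proposition \ref{prop52}, with $g=g_0r_1\ll d$ and with
$r_2$ in place of $r$. It gives $O(Q^\eps L/r_2Q)$. Summing over
$L,r_1,r_2,d$ we find
\begin{equation}\label{O1}
\mathcal O-\mathcal O^\sharp\ll M^2Q^{-1+\eps}=Q^{\Delta-1+\eps}.
\end{equation}
This is $o(Q)$ because $\Delta<2$.

\section{Estimating the polar terms}\label{sec6}

In \eqref{Ssharp} substitute $D\xi=\ell(1+x)$. Then $x$ has the sign of $h$.
By Mellin inversion, with
$\widetilde\Phi_0(s)=\int_0^\infty\Phi_0(\xi)\xi^{s-1}d\xi$, we obtain
\begin{equation}\label{O2}\begin{split}
\mathcal O^\sharp=\sum_\pm\frac{\zeta(1\pm2v)}{D^{1\pm v}}\,
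\frac1{2\pi i}\int_{(3/2)}&\widetilde\Phi_0(1-s)\widetilde K_\pm(s)Q^{1-s}\\
&\times\sum_{d,\ell}z(d,\ell)\ell^{s\pm v}H_\pm(s;d,\ell)\,ds,
\end{split}\end{equation}
where
\[
H_\pm(s;d,\ell)=\sum_{\substack{r\mid Rd\ell\\(r,D)=1}}\frac{\mu(r)}{g_0r}
\sum_{\substack{h\ge1\\(h,D)=1}}\frac{\tau_u(h)\sigma_\pm(g_0rh,\ell)}{h^s}.
\]
The function $\sigma_\pm(q,\ell)$ is multiplicative in $q$. Moreover
$\sigma_\pm(p^i,\ell)$ depends on $\ell$ only through the power of $p$
dividing $\ell$, and it is independent of $i$ once $p^i\nmid\ell$. Hence
\[
H_\pm(s;d,\ell)=\zeta(s+u)\zeta(s-u)\prod_pH_p,
\]
where each $H_p$ is a polynomial in $p^{-s}$. For $p\le y$ it is bounded in
$\Re s\ge0$, and it is the same for all $(d,\ell)$ in the support of $z$. For
$p>y$ put
\[
B_p=1-(1-p^{-s-u})(1-p^{-s+u})=\tau_u(p)p^{-s}-p^{-2s}.
\]
For $i\ge1$ we have $\sigma_\pm(p^i,\ell)=1-p^{-1\mp2v}$ if $p\nmid\ell$, and
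$\sigma_\pm(p^i,\ell)=1+p^{\mp2v}+O(1/p)$ if $p\,\|\,\ell$. The terms with
$p\mid r$ contribute $O(1/p)$ to $H_p$. Therefore, for $\Re s\ge0$,
\begin{equation}\label{Hp}
H_p=\begin{cases}
1-B_pp^{-1\mp2v}&\text{if }p\nmid d\ell,\\
1+B_pp^{\mp2v}+O(1/p)&\text{if }p\,\|\,\ell,\\
O(1)&\text{otherwise.}\end{cases}
\end{equation}
Here we used that $p^3\nmid\ell$, and that $p^{|u|+|v|}\ll1$ for
$p\mid d\ell$.

Let $\sigma_0=(\log Q)^{-3/4}$. The product of the $H_p$ converges absolutely
for $\Re s\ge\sigma_0$. The simple poles of $\zeta(s+u)\zeta(s-u)$ are
cancelled by the zeros in Lemma \ref{lem32}. So we may move the integration in
\eqref{O2} to the line $\Re s=\sigma_0$, and no residue arises. On this line
$\widetilde K_\pm(s)\ll(\log Q)^2$ by Lemma \ref{lem31}. We claim that also
\begin{equation}\label{claim}
\sum_{d,\ell}z(d,\ell)\ell^{s\pm v}\prod_pH_p\ll(1+|s|)^2(\log Q)^{O(1)}.
\end{equation}

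To prove this, take out the factors at $p\le y$ and the product of
$1-B_pp^{-1\mp2v}$ over all $p>y$. Together they are $\ll(\log Q)^{O(1)}$. Put
$m_i=dn_i$ in \eqref{z} and $s'=s\pm v$. What remains is
\begin{equation}\label{left}
\LL^2\sum_{m_1,m_2\le M}t(m_1,m_2)
P\Big(\frac{\log(M/m_1)}{\LL}\Big)P\Big(\frac{\log(M/m_2)}{\LL}\Big),
\end{equation}
where $t$ is a multiplicative function supported on pairs of squarefree
numbers prime to $R$. Since $p^sB_p\ll1$ for $p\le M$, it follows from
\eqref{Hp} that for $y<p\le M$
\[
t(p,1)=t(1,p)=-p^{s'-1}+O(1/p),\qquad
t(p,p)\ll p^{-1}+p^{2\sigma_0-2}\ll1/p.
\]
Consequently $t$ is the Dirichlet convolution of
$\mu(m_1)\mu(m_2)(m_1m_2)^{s'-1}$ with a function $t'$ such that
\[
\sum_{e_1,e_2\le M}|t'(e_1,e_2)|\ll\prod_{p\le M}\big(1+O(1/p)\big)
\ll(\log Q)^{O(1)}.
\]
For $1\le\xi\le Q$ we have $|\xi^{s'}|\ll\exp((\log\xi)^{1/4})$, while
$\sum_{n\le\xi}\mu(n)\ll\xi\exp(-c\sqrt{\log\xi})$ for some $c>0$. By partial
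summation,
\[
\sum_{n\le\xi}\mu(n)n^{s'-1}\ll1+|s|\qquad(\xi\le Q).
\]
The polynomial weights in \eqref{left} have bounded variation, so
\eqref{claim} follows.

Since $\widetilde\Phi_0$ decays rapidly, we conclude that
\[
\mathcal O^\sharp\ll Q\exp\big(-(\log Q)^{1/4}\big)(\log Q)^{O(1)}=o(Q).
\]
Together with \eqref{O1} this proves \eqref{goal}.

\section{Evaluating the diagonal terms}\label{sec7}

For $(m,R)=1$ and $m\le Q^2$, M\"obius inversion gives
\[
\Av\big(N^{\pm u}\delta_{(N,m)=1}\big)
=\frac{\varphi(m)}{m}\Av(N^{\pm u})+O(Q^{-1+\eps}),
\]
and $\Av(N^{\pm u})\to e^{\pm(a+b)}$. Hence \eqref{exact}, \eqref{z} and
\eqref{goal} yield
\begin{equation}\label{diag}
\Av\,I_2(N;T_{\ell_0}W_D\MM^2)=\delta_{D=1}\frac{\tau(\ell_0)}{\sqrt{\ell_0}}
\sum_\pm\frac{e^{\pm(a+b)}+o(1)}{\pm(a+b)}\,\LL\,J(\pm\alpha,\pm\beta)+o(1),
\end{equation}
where
\[
J(\alpha,\beta)=\sum_{m_1,m_2}x(m_1)x(m_2)\frac{\varphi(m_1m_2)}{m_1m_2}
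\sum_{\substack{d\mid(m_1,m_2)\\ \ell=m_1m_2/d^2}}
\frac{\tau_v(\ell)}{d\,\ell^{1+u}}.
\]
If we replace $x(m_i)$ by $\mu(m_i)m_i^{-s_i}$, keeping the condition
$(m_i,R)=1$, then this sum becomes an Euler product. Since
$\tau_v(p)p^{-u}=p^{-\alpha}+p^{-\beta}$, it equals
\[
\mathcal A(s_1,s_2)\,\zeta(1+s_1+s_2)
\prod_{i=1,2}\zeta(1+\alpha+s_i)^{-1}\zeta(1+\beta+s_i)^{-1}.
\]
Here $\mathcal A(s_1,s_2)=\sum\mathcal A_{e_1,e_2}e_1^{-s_1}e_2^{-s_2}$
converges absolutely and uniformly for $\Re s_i\ge-1/8$. At
$s_1=s_2=\alpha=\beta=0$ its factor at $p$ is $(1-1/p)^{-3}$ for $p\le y$ and
$1+O(p^{-2})$ for $p>y$. So $\mathcal A(0,0)\to\vartheta^{-3}A_2$, where
$A_2=1+O(1/y)$ with an absolute implied constant. Comparing coefficients,
\[
J(\alpha,\beta)=\sum_{e_1,e_2}\mathcal A_{e_1,e_2}\sum_{d}\frac1d\,
B\Big(\frac M{de_1}\Big)B\Big(\frac M{de_2}\Big),
\]
where, with $P(\xi)=\sum_{j\ge2}p_j\xi^j$,
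\[
B(\xi)=\sum_{j\ge2}\frac{p_j\,j!}{\LL^{j-1}}\,\frac1{2\pi i}\int_{(1)}
\frac{\xi^s}{\zeta(1+\alpha+s)\zeta(1+\beta+s)}\frac{ds}{s^{j+1}}.
\]
This vanishes for $\xi\le1$. For $1\le\xi\le Q$ we move the contour into the
classical zero-free region, passing the pole at $s=0$. Writing $\partial$ for
differentiation, we get
\[
B(\xi)=\frac1\LL\big((\partial+a)(\partial+b)P\big)\Big(\frac{\log\xi}{\LL}\Big)
+O\Big(\frac1{\LL^2}+\frac{\exp(-c\sqrt{\log\xi})}{\LL}\Big).
\]
Therefore
\[
\LL\,J(\pm\alpha,\pm\beta)\to\vartheta^{-3}A_2
\int_0^\Delta\big(P''+abP\pm(a+b)P'\big)^2.
\]
Since $2\int_0^\Delta(P''+abP)P'=P'(\Delta)^2+abP(\Delta)^2$, the sum over the
signs in \eqref{diag} tends to $\vartheta^{-3}A_2C_2(a,b)$.

The first moment is simpler. The error term of Lemma \ref{lem21} contributes
$O(\LL(M/Q)^{k/2})=o(1)$. The main term leads to
\[
\sum_m\frac{x(m)}{m^{1+\alpha}}\frac{\varphi(m)}m
\to\vartheta^{-1}A_1\big(P'(\Delta)+aP(\Delta)\big),\qquad A_1=1+O(1/y),
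\]
by the same contour argument with one zeta function. Also
$\Av(N^{\alpha/2})\to e^a$.

We can state the three results together. Let $\mu_\infty$ be the Sato--Tate
measure on $[-2,2]$. Let $X_i$ be its orthonormal polynomials, so that
$T_{p^i}=X_i(T_p)$. Put
\[
L_p(\lambda)=(1-\lambda p^{-1/2}+p^{-1})^{-1}=\sum_{i\ge0}X_i(\lambda)p^{-i/2}.
\]
For $j=0,1,2$ the integral $\int X_iL_p^j\,d\mu_\infty$ is $\delta_{i=0}$,
$p^{-i/2}$ and $(i+1)p^{-i/2}(1-1/p)^{-1}$ respectively. With $A_0=C_0=1$ we
have therefore proved, for $j=0,1,2$, that
\begin{equation}\label{full}
\Av\,I_j(N;\psi\,W_D\MM^j)\to\delta_{D=1}\frac{A_jC_j}{\vartheta^j}
\int\psi\prod_{p\le y}L_p(\lambda_p)^j\,d\mu_\infty(\lambda_p)
\end{equation}
whenever $\psi$ is a polynomial in the operators $T_p$ with $p\mid R/N_0$. The
convergence is uniform for $|a|,|b|\le1$.

In particular, in a basis of Hecke eigenforms the sums of $|A(F)|^2$ and of
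$|\Lambda_\alpha(\MM F)|^2$ are bounded on average. By Cauchy's inequality,
changing the weight $\psi$ by at most $\eps$ changes the left side of
\eqref{full} by $O(\eps)$. Hence \eqref{full} holds for every continuous
$\psi$.

\section{Removing the oldforms}\label{sec8}

Let $p\mid N_0$. The forms of level $N$ which are old at $p$ are spanned by
the mutually orthogonal planes $\{F,W_pF\}$, where $F$ runs over an orthogonal
basis of Hecke eigenforms of level $N/p$. Here $W_pF(z)=p^{k/2}F(pz)$. The
traces of $F$ and $W_pF$ to level $N/p$ are $(p+1)F$ and $\sqrt p\,T_pF$. So
the Gram matrix of the plane, relative to the norm of $F$ at level $N/p$, is
\[
(p+1)\begin{pmatrix}1&\varrho\\\varrho&1\end{pmatrix},\qquad
\varrho=\frac{\sqrt p\,\lambda_F(p)}{p+1}.
\]
On the pair $(F,W_pF)$, the functionals $A$ and $\Lambda_\alpha$ take the
values $(1,0)$ and $(p^{\alpha/2},p^{-\alpha/2})$ times their values on $F$ at
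level $N/p$. The involution $W_p$ exchanges the two vectors.

Inverting the Gram matrix, we see that the contribution of these planes to
$I_j$ is the corresponding moment at level $N/p$ with an extra weight. Up to
$O(1/\log Q)$ this weight is
\begin{equation}\label{wts}
\frac{1}{(p+1)(1-\varrho^2)},\qquad
\frac{1}{(p+1)(1+\varrho)},\qquad
\frac{2}{(p+1)(1+\varrho)}
\end{equation}
for $j=0,1,2$. If $W_p$ is inserted, the first weight is multiplied by
$-\varrho$ and the other two are unchanged. The operator $\MM$ is the same at
the levels $N$ and $N/p$, so \eqref{full} applies with $N_0/p$ in place of
$N_0$. The error $O(1/\log Q)$ is harmless by the end of Section \ref{sec7}.

To compute the integrals, note that $(1-\varrho)L_p=p/(p+1)$. Also
$p\,d\mu_\infty/((p+1)(1-\varrho^2))$ is the $p$-adic Plancherel measure. It is
even and gives $X_{2i}$ the integral $p^{-i}$, so it gives $L_p$ the integral
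$(1-p^{-2})^{-1}$. The factors at $p$ in the limits are therefore as follows.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{l|ccc}
&j=0&j=1&j=2\\\hline
\text{all forms}&1&1&\frac{p}{p-1}\\
\text{all forms, with }W_p&0&0&0\\
\text{old at }p&\frac1p&\frac1{p+1}&\frac{2p^2}{(p+1)^2(p-1)}\\
\text{old at }p\text{, with }W_p&0&\frac1{p+1}&\frac{2p^2}{(p+1)^2(p-1)}
\end{array}
\]
Subtract the old part and insert the projection $\frac12(1+wW_p)$, where
$w=\pm1$. In all six cases the resulting factor is
\begin{equation}\label{new}
\frac12\Big(1-\frac1p\Big)\Big(1+\frac wp\Big)^{-j}.
\end{equation}

By Atkin--Lehner theory the projections onto the old spaces at different
primes $p\mid N_0$ commute. For forms which are old at several of these
primes, the Gram matrix is the tensor product of the matrices above. So by
inclusion and exclusion the limit for the forms which are new at every
$p\mid N_0$ has the factor \eqref{new} at each such $p$. In the notation
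\eqref{Lp}, the $j$-th moment over $\BB(N)$ with the operator $\psi\MM^j$ tends
to
\[
A_jC_j\vartheta^{-j}\,\nu\Big(\psi\prod_{p\le y}L_p^j\Big).
\]
Replacing $\psi$ by $\psi\,\vartheta^j\prod_{p\le y}L_p^{-j}$ and recalling
\eqref{moll}, we obtain Theorem \ref{thm2}.

\appendix
\section{Removing the harmonic weights}

Here we deduce Theorem \ref{thm1} from \eqref{CS}. Implied constants no longer
depend on $y$. If $F$ is the scaled multiple of a newform $f$ of squarefree
level $N$, then by \cite[Lemma 2.5]{ILS}
\begin{equation}\label{harm}
|A(F)|^2=\frac{2\pi^2}{(k-1)N\,L(1,\sym f)}.
\end{equation}
The Euler factor of $L(1,\sym f)$ is $(1-p^{-2})^{-1}$ at $p\mid N$, and it is
$(1-p^{-2})^{-1}\sum_{i\geq 0}\lambda_f(p^{2i})p^{-i}$ at $p\nmid N$. We take
for $\psi$ the product of these factors over $p\le y$. Then
$(\log y)^{-3}\ll\psi\ll(\log y)^3$ and $\nu(\psi)\gg(\log y)^{-4}$. Put
$\omega_y(f)=\psi(f)/L(1,\sym f)$.

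\begin{lemma}\label{lemA}
Let $f$ run over the newforms of weight $k$ and squarefree level $N\asymp Q$.
Then
\[
\limsup_{Q\to\infty}Q^{-2}\sum_f|\omega_y(f)-1|\ll(\log y)^3y^{-1/2}.
\]
\end{lemma}

\begin{proof}
We have $\omega_y(f)^{-1}=(1+O(1/y))D_f(1)$, where
\[
D_f(s)=\sum_{(n,NR)=1}\lambda_f(n^2)n^{-s}.
\]
The lifts $\sym f$ are cuspidal and satisfy the Ramanujan bound, and they are
distinct by \cite{Ra}. The density theorem of Kowalski and Michel
\cite[Theorem 2]{KM2} therefore gives $\delta>0$ with the following property.
For all but $O(Q^{1/2})$ of our forms, $L(s,\sym f)$ has no zero with
$\Re s\ge1-\delta$ and $|\Im s|\le(\log Q)^3$. The exceptional forms are
negligible, because $L(1,\sym f)\gg Q^{-\eps}$ by \cite{HL}.

For the other forms, the Borel--Carath\'eodory and three circles theorems give
$D_f(s)\ll Q^\eps$ for $\Re s\ge1-\delta/2$ and $|\Im s|\le(\log Q)^2$, once
$Q$ is large. Shifting a contour, we get
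\[
D_f(1)-1=\sum_{\substack{y<n\le Q^{1/50}\\(n,NR)=1}}
\frac{\lambda_f(n^2)}{n}\exp(-nQ^{-1/100})+o(1).
\]
For $(mn,N)=1$, Petersson's formula over a Hecke basis of the whole space
gives
\[
\sum_F|A(F)|^2\lambda_F(m)\lambda_F(n)
=\delta_{m=n}+O\big((mn)^{1/4+\eps}N^{-1+\eps}\big);
\]
see \cite[Corollary 2.2]{ILS}. By positivity, the sum of
$|A(F)|^2|\omega_y(f)^{-1}-1|^2$ over the non-exceptional newforms of level
$N$ is $O(1/y)+o(1)$. By \eqref{harm},
\[
|\omega_y(f)-1|\ll Q(\log y)^3|A(F)|^2\,|\omega_y(f)^{-1}-1|.
\]
The lemma now follows from Cauchy's inequality.
\end{proof}

For squarefree $N$ choose $\BB(N)$ so that it contains multiples of all the
newforms of level $N$. Its other members then lie in the sum of the spaces
which are old at some $p\mid N_1$. At every level the sum of $|A(F)|^2$ over a
basis is $O(1)$. So by \eqref{wts} these other members have total weight
$O(\sum_{p\mid N_1}1/p)$, and on average this is $O((\log y)/y)$. The numbers
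$N_1$ which are not squarefree form a proportion $O((\log y)/y)$ as well. Thus
we may restrict \eqref{CS} to newforms of squarefree level, if we replace
$O(1/y)$ by $O((\log y)^8/y)$.

Let $\Psi\ge0$ be smooth and compactly supported in $(0,\infty)$. Take
$\Phi(\xi)=N_0\xi\,\Psi(N_0\xi)$, so that $\Phi(N_1/Q)/N=\Psi(N/Q)/Q$. Use
\eqref{harm} and sum over $N_0\mid R$. Writing $N_f$ for the level of $f$, we
obtain
\[
\sum_{\Lambda(f)\ne0}\Psi\Big(\frac{N_f}Q\Big)\omega_y(f)\ge
\Big(\kappa+O\Big(\frac{(\log y)^8}{y}\Big)+o(1)\Big)
\sum_f\Psi\Big(\frac{N_f}Q\Big)\omega_y(f),
\]
where both sums are over newforms of squarefree level. By Lemma \ref{lemA},
letting first $Q$ and then $y$ tend to infinity,
\[
\sum_{\Lambda(f)\ne0}\Psi(N_f/Q)\ge(\kappa-o(1))\sum_f\Psi(N_f/Q).
\]

For the first choice of $\Lambda$, the condition $\Lambda(f)\neq0$ says that
$f$ is even and $L(1/2,f)\ne0$. For the second, it says that $f$ is odd and
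$L'(1/2,f)\ne0$. By \eqref{count} each sign accounts for half of the sum on
the right. Let $\Psi$ increase to the characteristic function of $(0,1)$, and
let $\Delta\to2$ in \eqref{kappa}. This proves Theorem \ref{thm1}.

\end{document}
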